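\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}

\newcommand{\kk}{\Bbbk}
\newcommand{\ot}{\otimes}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ydg}{{}^{\kk\Gamma}_{\kk\Gamma}\mathcal{YD}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\sh}{\operatorname{sh}}

\begin{document}

\title[A short proof of generation in degree one]
{A short proof that pointed Hopf algebras over abelian groups are generated in degree one}
\author{Claude}
\date{Autonomous unpublished manuscript}

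\begin{abstract}
Angiono and Garc\'ia Iglesias proved that group-like and skew-primitive elements generate every finite-dimensional pointed Hopf algebra with abelian group and standard braiding. We give a short proof, valid for all braidings over abelian groups. It uses no classification, no presentation of Nichols algebras and no PBW basis. One uniform argument gives the quantum Serre relations, and an induction on the top degree does the rest.
\end{abstract}

\maketitle

\section*{Introduction}

Let $H$ be a finite-dimensional pointed Hopf algebra over an algebraically closed field of characteristic zero, and let $\Gamma$ be its group of group-likes. To recover $H$ from a Nichols algebra by the Lifting method \cite{AS2}, one has to know that $H$ is generated by group-like and skew-primitive elements. Andruskiewitsch and Schneider conjectured that this is always so \cite[Conjecture 1.4]{AS1}. Among the established cases are the following:
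\begin{itemize}
\item $\Gamma$ is abelian, of order prime to $210$ \cite[Theorem 5.5]{AS3};
\item $\Gamma$ is abelian and the infinitesimal braiding is of standard type, by Angiono and Garc\'ia Iglesias \cite{AG};
\item $\Gamma$ is any abelian group, by Angiono \cite[Theorem 4.15]{A2};
\item $\dim H$ is odd \cite{AHV}.
\end{itemize}
A proof for arbitrary groups has recently been proposed by Xiong \cite{X}. We have seen its statement but not its argument, so we make no comparison with it, and we do not use it.

The proofs in \cite{AG} and \cite{A2} start from a presentation of the Nichols algebra, obtained in \cite{A1} for standard braidings, and treat the relations one at a time. A relation that fails yields a new primitive element, hence a larger Dynkin diagram. This diagram is then excluded by means of Heckenberger's classification \cite{H2}.

Here we prove the main theorem of \cite{AG} without the presentation and without the classification. The hypothesis of standard type plays no role, so Theorem \ref{thm:main} covers all abelian groups. There are two steps.

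The first step is a new proof of the quantum Serre relations. If one of them fails, we find a reducible Yetter-Drinfeld module which is free of rank one over $\kk[x]/(x^N)$ and has a finite-dimensional Nichols algebra. Modulo free modules, its two composition factors differ by a shift. In characteristic zero this splits each positive degree into two halves that differ by a shift, whereas the top degree of a finite Nichols algebra cannot split. The resulting Lemma \ref{lem:key} is of the same kind as the semisimplicity theorem in \cite{AA}. That theorem is deduced from generation in degree one, and we argue in the opposite direction.

In the second step, the Serre relations allow us to reflect any finite-dimensional pre-Nichols algebra. It follows that its top degree depends only on the braiding, which forces it to be the Nichols algebra. Reflections come from \cite{H1,AHS}, and we use the categorical form given in \cite{HS1}. The closest precedent for this step is Heckenberger's characterization of Nichols algebras through Lusztig isomorphisms \cite[Theorem 7.1]{H3}.

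Section 1 collects the tools, all of which are formal and hold in any characteristic. Section 2 contains the two steps and the main result.

\section{Preliminaries}

\subsection{Conventions}
The field $\kk$ is algebraically closed of characteristic $0$. We write $(n)_q=1+q+\dots+q^{n-1}$, and $\binom nk_q$ for the Gaussian binomial coefficients. For generalities on Yetter-Drinfeld modules, bosonization and Nichols algebras see \cite{AS2,HS2}. A \emph{pre-Nichols algebra} of $V$ is a graded braided Hopf algebra $S=\bigoplus_{n\ge0}S(n)$ with $S(0)=\kk$, generated by $S(1)=V$. It maps onto the Nichols algebra $\B(V)$.

\subsection{Braided vector spaces and symmetrizers}
Let $(X,c)$ be a braided vector space. The \emph{quantum symmetrizer} $Q_n$ is the operator on $X^{\ot n}$ given by the sum of the lifts to the braid group, along reduced words, of all elements of $\Sym_n$. Let $\Delta_{i,j}$ and $\cS_n$ be the components of the coproduct and of the antipode of $T(X)$, seen as operators on $X^{\ot(i+j)}$ and $X^{\ot n}$. They are linear combinations of braids. The two coset decompositions of $\Sym_{i+j}$ with respect to $\Sym_i\times\Sym_j$ give
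\begin{equation}\label{eq:factor}
Q_{i+j}=(Q_i\ot Q_j)\Delta_{i,j}=\sh_{i,j}(Q_i\ot Q_j),
\end{equation}
where $\sh_{i,j}$ is the sum of the lifts of the $(i,j)$-shuffles.

If $K$ is a graded braided Hopf algebra with $K(0)=\kk$, then $Q_n$ is the composite $K(1)^{\ot n}\to K(n)\to K(1)^{\ot n}$ of the iterated product and coproduct. Hence
\begin{equation}\label{eq:vanish}
\dim K<\infty\quad\Longrightarrow\quad Q_n=0\text{ on }K(1)^{\ot n}\text{ for all large }n.
\end{equation}

The next identity is a version of the usual Larson-Sweedler computation with integrals. It will replace the fact that the top degree of a finite-dimensional Nichols algebra is one-dimensional. Let $c_{n,n}$ be the braiding of $X^{\ot n}$ with itself.

\begin{lem}\label{lem:top}
For each $n\ge1$ there are linear combinations of braids $u,a_k,b_k$ such that
\begin{equation}\label{eq:top}
(Q_n\ot Q_n)\,c_{n,n}=u\ot Q_n+\sum_{k=1}^n a_k\,(\id^{\ot(n-k)}\ot\, Q_{n+k})\,b_k .
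\end{equation}
\end{lem}

\begin{proof}
Let $v,w\in X^{\ot n}$. In the braided tensor product algebra $T(X)\ot T(X)$, the antipode axiom gives
$$\bigl(\cS(v^{(1)})\ot1\bigr)\,\Delta(v^{(2)}w)=(1\ot v)\,\Delta(w).$$
The component of bidegree $(n,n)$ of this equality reads
$$\sum_{k=0}^n(\cS_{n-k}\ot\Delta_{k,n})(\Delta_{n-k,k}\ot\id^{\ot n})=c_{n,n}.$$
Compose on the left with $Q_n\ot Q_n$. By \eqref{eq:factor}, the $k$-th summand becomes
$$(\sh_{n-k,k}\ot\id^{\ot n})\,(Q_{n-k}\cS_{n-k}\ot Q_{n+k})\,(\Delta_{n-k,k}\ot\id^{\ot n}).$$
For $k\geq1$ this has the required form, and for $k=0$ it is $Q_n\cS_n\ot Q_n$.
\end{proof}

\subsection{Yetter-Drinfeld modules in rank one}\label{subsec:yd}
Fix a bicharacter $\chi$ of $G=\Z^\theta$, and write $g_\alpha\in\kk G$ for the group-like given by $\alpha\in G$. Let $\cV$ be the category of finite-dimensional $G$-graded vector spaces. We regard them as Yetter-Drinfeld modules over $\kk G$, where $g_\alpha$ acts in degree $\gamma$ by $\chi(\alpha,\gamma)$.

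Let $\beta\in G$ be such that $q=\chi(\beta,\beta)$ has finite order $N\ge2$. Then
$$A_\beta=\kk[x]/(x^N),\qquad x\text{ primitive of degree }\beta,$$
is a Hopf algebra in $\cV$, with dual $A_{-\beta}$. Let $\cC_\beta$ be the braided abelian category of those Yetter-Drinfeld modules over $A_\beta\#\kk G$ whose underlying Yetter-Drinfeld module over $\kk G$ belongs to $\cV$. On such a module, $x$ raises degrees by $\beta$, and the coaction has the form
\begin{equation}\label{eq:degrees}
\delta(v)=\sum_{k\geq 0}x^kg_{\gamma-k\beta}\ot v_k,\qquad \deg v=\gamma,\quad \deg v_k=\gamma-k\beta,\quad v_0=v.
\end{equation}
We need two general facts.

\smallskip
\noindent\textbf{Bosonization} (Radford, Majid; see \cite{HS2}). Let $S$ be a Hopf algebra in $\cV$ with a Hopf subalgebra $A_\beta$ and a Hopf algebra retraction $\pi:S\to A_\beta$. Then the algebra $K$ of right coinvariants is a Hopf algebra in $\cC_\beta$. The action is the adjoint one and the coaction is $(\pi\ot\id)\Delta$, both computed in $S\#\kk G$. Multiplication $K\ot A_\beta\to S$ is an isomorphism in $\cV$. Conversely, every Hopf algebra $K$ in $\cC_\beta$ arises in this way from a Hopf algebra $S=K\#A_\beta$ in $\cV$.

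\smallskip
\noindent\textbf{Duality} (\cite[Theorem 7.1]{HS1}; see also \cite[Theorem 3.20]{BLS}). There is an isomorphism of braided monoidal categories $\Omega:\cC_\beta\to\cC_{-\beta}$ which does not change the underlying objects of $\cV$. In particular, $\Omega$ takes Hopf algebras to Hopf algebras.

\subsection{Working modulo free modules}\label{subsec:stable}
Put $A=A_\beta$. The bounded derived category $D^b(\cC_\beta)$ is braided monoidal, with the Koszul sign rule. Call an object \emph{perfect} if, as a complex of $A$-modules, it is quasi-isomorphic to a bounded complex of free modules of finite rank.

The perfect objects form a thick subcategory, which is also a tensor ideal. Indeed, any bounded complex $C'$ has a finite filtration by subcomplexes of graded $A$-modules with one-dimensional quotients. As $x$ acts on $C\ot C'$ by $x\ot1+g_\beta\ot x$, this complex of $A$-modules is filtered by shifts of $C$. So $C\ot C'\cong C'\ot C$ is perfect if $C$ is.

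Let $\cD$ be the Verdier quotient \cite[\S2.1]{N} of $D^b(\cC_\beta)$ by the perfect objects, as in Rickard's description of stable categories \cite{R}. Since we divide by a tensor ideal, the tensor product and the braiding descend to $\cD$. The objects that vanish in $\cD$ are exactly the perfect ones. As $A$ is local and self-injective,
\begin{equation}\label{eq:free}
\text{an object of $\cC_\beta$ is zero in $\cD$ if and only if it is free over $A$.}
\end{equation}

Call a morphism $f$ of $\cD$ \emph{nil} if $f^{\ot r}=0$ for some $r\geq1$. This is the smash nilpotence familiar from the theory of motives, see e.g.\ \cite{K}. If $f\ot f$ is nil, then so is $f$. Composites and tensor products of a nil morphism with arbitrary morphisms are nil, since the braiding lets us reorder tensor factors. In particular the shifts $f[\pm1]\cong\id_{\kk[\pm1]}\ot f$ are nil. Finally, sums of nil morphisms are nil: if $f^{\ot r}=0$ and $h^{\ot r}=0$, then every term in the expansion of $(f+h)^{\ot 2r}$ vanishes after reordering.

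\section{Generation in degree one}

We keep the notation of \ref{subsec:yd} and \ref{subsec:stable}. Our first goal is Proposition \ref{pro:serre}, on the quantum Serre relations. It rests on the following Lemma.

\begin{lem}\label{lem:key}
Let $M\in\cC_\beta$ be free of rank one over $A=A_\beta$. If $Q_n=0$ on $M^{\ot n}$ for all large $n$, then $M$ is simple.
\end{lem}

\begin{proof}
Suppose that $0\ne Z\subsetneq M$ is a subobject, and put $Y=M/Z$. Let
$$X=Z\oplus Z[1],$$
a complex with zero differential. We prove that $Q_n$, acting on $X^{\ot n}$, is nil for large $n$ and is not nil for $n=1$. We then show that there can be no last $n$ for which it is not nil.

\smallskip
\emph{Step 1: $Q_n$ vanishes in $\cD$ for large $n$.}
Filter $M^{\ot n}$ by the number of tensor factors lying in $Z$. The braid group preserves this filtration, and the associated graded representation is $(Z\oplus Y)^{\ot n}$. So $Q_n=0$ on $(Z\oplus Y)^{\ot n}$ for large $n$. Since $M$ is zero in $\cD$, the triangle $Z\to M\to Y\to Z[1]$ shows that $Y\cong Z[1]$ there. Thus $Z\oplus Y\cong X$ in $\cD$, and the claim follows from the naturality of the braiding.

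\smallskip
\emph{Step 2: $Q_1=\id_X$ is not nil.}
We have $Z=x^{N-b}M$ with $0<b<N$. Up to a monomial factor, the Hilbert polynomial of $Z^{\ot r}$ is therefore $\bigl((b)_t\bigr)^r$, where $t$ records the multiples of $\beta$. It does not vanish at $t=q$. But the Hilbert polynomial of a graded $A$-module that is free is divisible by $(N)_t$, which does vanish at $t=q$. By \eqref{eq:free}, the direct summand $Z^{\ot r}$ of $X^{\ot r}$ is nonzero in $\cD$ for every $r$.

\smallskip
\emph{Step 3: $Q_n$ splits into two halves, for every $n\geq1$.}
Write $X=Z\ot U$ with $U=\kk\oplus\kk[1]$. The braid group acts diagonally on $X^{\ot n}\cong Z^{\ot n}\ot U^{\ot n}$, and on $U^{\ot n}$ it acts through $\Sym_n$ with Koszul signs. Let $v_1,\dots,v_n$ be the basis of the permutation representation $\kk^n$. Send the basic tensor whose factors from $\kk[1]$ are in positions $i_1<\dots<i_k$ to $v_{i_1}\wedge\dots\wedge v_{i_k}$. This identifies the $\Sym_n$-module $U^{\ot n}$ with the exterior algebra $\Lambda(\kk^n)$, where $\Lambda^k$ has cohomological degree $-k$.

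Because $n\ne0$ in $\kk$, we have $\kk^n=\kk v\oplus W$, where $v=v_1+\dots+v_n$ and $W$ consists of the vectors with coordinate sum zero. Hence $\Lambda(\kk^n)=\Lambda(W)\oplus v\wedge\Lambda(W)$, and $v$ is invariant. Setting $P=Z^{\ot n}\ot\Lambda(W)$, we obtain
$$X^{\ot n}\cong P\oplus P[1],\qquad Q_n=s\oplus s[1]$$
for an endomorphism $s$ of $P$.

\smallskip
\emph{Step 4: the contradiction.}
By Steps 1 and 2, there is a largest $n\ge1$ such that $Q_n$ is not nil. Apply \eqref{eq:top} to $X$ and take its component from $P\ot P[1]$ to $P[1]\ot P$. The left side gives $(s[1]\ot s)\,c_{P,P[1]}$. The term $u\ot Q_n$ gives zero, because $Q_n$ keeps the second tensor factor inside $P[1]$. The other terms are nil by the choice of $n$.

As $c_{P,P[1]}$ is invertible, $s[1]\ot s\cong(s\ot s)[1]$ is nil. Then $s$ is nil, and so is $Q_n=s\oplus s[1]$. This contradicts the choice of $n$.
\end{proof}

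Let $F=(f_1,\dots,f_\theta)$ be a basis of $G=\Z^\theta$. We say that a Hopf algebra $S$ in $\cV$ has \emph{type $F$} if it is generated as an algebra by nonzero elements $x_1,\dots,x_\theta$ of degrees $f_1,\dots,f_\theta$. Such an $S$ is finite-dimensional by the definition of $\cV$, and the $x_j$ are primitive for degree reasons.

Let $S$ have type $F$. Fix $i$, and put $q=\chi(f_i,f_i)$. Let $N\ge2$ be minimal with $x_i^N=0$. Expanding $\Delta(x_i^N)=0$, we get $\binom Nk_q=0$ for $0<k<N$. For $k=1$, this says that $q$ has finite order $\ell\geq2$ dividing $N$. Since $\binom N\ell_q=N/\ell\ne0$, we have $\ell=N$. So $N$ is the order of $q$, and $x_i$ generates $A=A_{f_i}$.

The projection onto the components with degree in $\N_0f_i$ is a Hopf algebra retraction $\pi:S\to A$. Thus $S=K\#A$ for a Hopf algebra $K$ in $\cC_{f_i}$. The total degree in the $x_j$, $j\ne i$, makes $K$ a graded Hopf algebra with $K(0)=\kk$. For $j\ne i$, set
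\begin{gather*}
p_j=\chi(f_i,f_j)\chi(f_j,f_i),\qquad M_j=(\ad_cA)(x_j)\subseteq K(1),\\
m_{ij}=\min\{m\ge0:(m+1)_q(1-q^mp_j)=0\}\le N-1.
\end{gather*}
The $M_j$ generate $K$. Indeed, the subalgebra $K'$ that they generate is stable under $\ad_cx_i$. So $K'A$ is a subalgebra containing all the generators of $S$, which forces $K'=K$.

\begin{pro}\label{pro:serre}
For $j\ne i$, the space $M_j$ is a simple object of $\cC_{f_i}$, with basis $(\ad_cx_i)^k(x_j)$, $0\le k\le m_{ij}$. In particular, $(\ad_cx_i)^{m_{ij}+1}(x_j)=0$.
\end{pro}

\begin{proof}
Write $m=m_{ij}$, $p=p_j$ and $y_k=(\ad_cx_i)^k(x_j)$, so that $y_{k+1}=x_iy_k-q^k\chi(f_i,f_j)y_kx_i$. Since $\delta=(\pi\ot\id)\Delta$ is multiplicative, induction on $k$ gives the well-known formula
\begin{equation}\label{eq:coaction}
\delta(y_k)=\sum_{l=0}^k\binom kl_q\ \prod_{h=l}^{k-1}(1-q^hp)\ x_i^{k-l}g_{f_j+lf_i}\ot y_l .
\end{equation}
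So $M_j$ is a subobject of $K(1)$. The scalar in the term $l=k-1$ is
$$\lambda_k=(k)_q(1-q^{k-1}p).$$
Let $d\le N$ be minimal with $y_d=0$. Then $y_0,\dots,y_{d-1}$ have distinct degrees and form a basis of $M_j$. From $\delta(y_d)=0$ we get $\lambda_d=0$, hence $d\ge m+1$.

Suppose that $d>m+1$. Then $m+1<N$, so $q^mp=1$. As $0<d-1-m<N$, we have $q^{d-1}p\neq1$. Thus $(d)_q=0$, that is, $d=N$, and $M_j$ is free of rank one over $A$. By \eqref{eq:vanish} and Lemma \ref{lem:key}, it is simple. However, $q^mp=1$ and \eqref{eq:coaction} show that $y_{m+1},\dots,y_{N-1}$ span a nonzero proper subobject. This contradiction proves that $d=m+1$.

A nonzero subobject of $M_j$ is graded, so it contains some $y_k$ with $k\leq m$. Since $\lambda_1,\dots,\lambda_m\ne0$, it contains $y_0$, and hence equals $M_j$.
\end{proof}

We can now reflect $S$. Let $s_iF$ be the basis of $G$ formed by $-f_i$ and the $f_j+m_{ij}f_i$, $j\ne i$. Like $N$, it depends only on $\chi$, $F$ and $i$.

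\begin{lem}\label{lem:reflection}
The Hopf algebra $R_iS:=\Omega(K)\#A_{-f_i}$ has type $s_iF$.
\end{lem}

\begin{proof}
Let $\xi$ be the generator of $A_{-f_i}$. For $j\ne i$, choose $z_j\ne0$ in $\Omega(M_j)$ of degree $f_j+m_{ij}f_i$. None of the degrees $\deg z_j+kf_i$, $k>0$, occurs in $\Omega(M_j)$. So \eqref{eq:degrees}, with $\beta=-f_i$, gives $\delta(z_j)=g_{\deg z_j}\ot z_j$. By the Yetter-Drinfeld condition, $A_{-f_i}\cdot z_j$ is then a subobject of $\Omega(M_j)$. The latter is simple by Proposition \ref{pro:serre}, so it is spanned by the elements $(\ad_c\xi)^k(z_j)$.

Since $\Omega$ is a monoidal equivalence and the $M_j$ generate $K$, the $\Omega(M_j)$ generate $\Omega(K)$. Therefore $\xi$ and the $z_j$ generate $R_iS$.
\end{proof}

Let $E=(e_1,\dots,e_\theta)$ be the canonical basis of $G$, and let $\hgt:G\to\Z$ be the homomorphism with $\hgt(e_i)=1$ for all $i$. For $0\neq L\in\cV$, put
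$$\tau(L)=\max\{\hgt(\gamma):L_\gamma\ne0\}.$$
This number is additive on tensor products, and it is nonnegative if $L$ is an algebra. For a Hopf algebra of type $E$, it is the usual top degree.

\begin{lem}\label{lem:height}
If $S$ and $T$ have the same type $F$, then $\tau(S)=\tau(T)$.
\end{lem}

\begin{proof}
We use induction on $\tau(S)\geq0$, for all $F$ at once. If $\hgt(f_i)\le0$ for every $i$, then $\tau(S)=0=\tau(T)$. Otherwise choose $i$ with $\hgt(f_i)>0$. In $\cV$ we have $S\cong K\ot A_{f_i}$ and $R_iS\cong K\ot A_{-f_i}$. Hence
$$\tau(R_iS)=\tau(K)=\tau(S)-(N-1)\hgt(f_i)<\tau(S).$$
Likewise $\tau(R_iT)=\tau(T)-(N-1)\hgt(f_i)$, with the same $N$. By Lemma \ref{lem:reflection}, both $R_iS$ and $R_iT$ have type $s_iF$. The inductive hypothesis gives $\tau(R_iS)=\tau(R_iT)$, and so $\tau(S)=\tau(T)$.
\end{proof}

The two main results follow.

\begin{theorem}\label{thm:prenichols}
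Let $\Gamma$ be a finite abelian group and let $S$ be a finite-dimensional pre-Nichols algebra of $V$ in $\ydg$. Then $S\cong\B(V)$.
\end{theorem}

\begin{proof}
Choose a basis $x_1,\dots,x_\theta$ of $V$ such that each $\kk x_i$ is a Yetter-Drinfeld submodule. Define the bicharacter $\chi$ by $c(x_i\ot x_j)=\chi(e_i,e_j)\,x_j\ot x_i$. It is enough to show that $\dim S=\dim\B(V)$.

Order $\N_0^\theta$ first by height and then lexicographically. Filter $S$ by the spans of the monomials in the $x_i$ of multidegree at most $\alpha$, for $\alpha\in\N_0^\theta$. This is a Hopf algebra filtration in $\ydg$, because the order is compatible with addition and the $x_i$ are primitive. The associated graded object is a $\Z^\theta$-graded pre-Nichols algebra of $V$ of the same dimension as $S$. Replacing $S$ by it, we may assume that $S$ is also a Hopf algebra in $\cV$, of type $E$.

The quotient $\B(V)$ has type $E$ as well. By Lemma \ref{lem:height}, $S$ and $\B(V)$ have the same top degree $n$. Consider
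$$L=\{a\in S:\ x_ia=0\text{ for all }i\}\supseteq S(n).$$
The map $a\mapsto\bigl(\sum_{g\in\Gamma}g\bigr)a$ embeds $L$ into the space of left integrals of $S\#\kk\Gamma$. This space is one-dimensional by the Larson-Sweedler theorem \cite[Theorem 2.1.3]{Mo}, so $L=S(n)$.

If the kernel of $S\to\B(V)$ were nonzero, its highest nonzero component would lie in $L$. The kernel would then contain $S(n)$, contrary to $\B(V)(n)\ne0$.
\end{proof}

\begin{theorem}\label{thm:main}
Every finite-dimensional pointed Hopf algebra $H$ whose group $\Gamma$ of group-likes is abelian is generated by group-like and skew-primitive elements. In particular, this holds when the infinitesimal braiding of $H$ is of standard type.
\end{theorem}

\begin{proof}
We use the reduction of Andruskiewitsch and Schneider. Write $\gr H=R\#\kk\Gamma$ for the coradical filtration. Then $R$ is a graded Hopf algebra in $\ydg$, with $R(0)=\kk$ and with $R(1)$ as its space of primitives. A finite-dimensional connected graded Hopf algebra in $\ydg$ is generated in degree one if and only if all primitives of its dual have degree one \cite[Lemma 5.5]{AS1}.

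So $R^*$ is a pre-Nichols algebra, and it is a Nichols algebra by Theorem \ref{thm:prenichols}. By the same criterion, $R(1)$ generates $R$. Hence the term $H_1$ of the coradical filtration generates $H$. Finally, $H_1$ is spanned by group-like and skew-primitive elements, by the Taft-Wilson theorem \cite[Theorem 5.4.1]{Mo}.
\end{proof}

\begin{thebibliography}{AHV}

\bibitem[AA]{AA} N. Andruskiewitsch and I. Angiono, \emph{On Nichols algebras over basic Hopf algebras}, Math. Z. \textbf{296} (2020), 1429--1469.

\bibitem[AHS]{AHS} N. Andruskiewitsch, I. Heckenberger and H.-J. Schneider, \emph{The Nichols algebra of a semisimple Yetter-Drinfeld module}, Amer. J. Math. \textbf{132} (2010), 1493--1547.

\bibitem[AHV]{AHV} N. Andruskiewitsch, I. Heckenberger and L. Vendramin, \emph{Pointed Hopf algebras of odd dimension and Nichols algebras over solvable groups}, preprint (2024).

\bibitem[AS1]{AS1} N. Andruskiewitsch and H.-J. Schneider, \emph{Finite quantum groups and Cartan matrices}, Adv. Math. \textbf{154} (2000), 1--45.

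\bibitem[AS2]{AS2} N. Andruskiewitsch and H.-J. Schneider, \emph{Pointed Hopf algebras}, in: New directions in Hopf algebras, MSRI Publ. \textbf{43}, Cambridge Univ. Press, 2002, 1--68.

\bibitem[AS3]{AS3} N. Andruskiewitsch and H.-J. Schneider, \emph{On the classification of finite-dimensional pointed Hopf algebras}, Ann. of Math. \textbf{171} (2010), 375--417.

\bibitem[A1]{A1} I. Angiono, \emph{On Nichols algebras with standard braiding}, Algebra Number Theory \textbf{3} (2009), 35--106.

\bibitem[A2]{A2} I. Angiono, \emph{On Nichols algebras of diagonal type}, J. Reine Angew. Math. \textbf{683} (2013), 189--251; arXiv:1104.0268.

\bibitem[AG]{AG} I. Angiono and A. Garc\'ia Iglesias, \emph{Pointed Hopf algebras with standard braiding are generated in degree one}, arXiv:1004.3312.

\bibitem[BLS]{BLS} A. Barvels, S. Lentner and C. Schweigert, \emph{Partially dualized Hopf algebras have equivalent Yetter-Drinfel'd modules}, J. Algebra \textbf{430} (2015), 303--342; arXiv:1402.2214.

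\bibitem[H1]{H1} I. Heckenberger, \emph{The Weyl groupoid of a Nichols algebra of diagonal type}, Invent. Math. \textbf{164} (2006), 175--188.

\bibitem[H2]{H2} I. Heckenberger, \emph{Classification of arithmetic root systems}, Adv. Math. \textbf{220} (2009), 59--124.

\bibitem[H3]{H3} I. Heckenberger, \emph{Lusztig isomorphisms for Drinfel'd doubles of bosonizations of Nichols algebras of diagonal type}, J. Algebra \textbf{323} (2010), 2130--2182; arXiv:0710.4521.

\bibitem[HS1]{HS1} I. Heckenberger and H.-J. Schneider, \emph{Yetter-Drinfeld modules over bosonizations of dually paired Hopf algebras}, Adv. Math. \textbf{244} (2013), 354--394; arXiv:1111.4673.

\bibitem[HS2]{HS2} I. Heckenberger and H.-J. Schneider, \emph{Hopf algebras and root systems}, Math. Surveys Monogr. \textbf{247}, Amer. Math. Soc., 2020.

\bibitem[K]{K} S.-I. Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. \textbf{331} (2005), 173--201.

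\bibitem[Mo]{Mo} S. Montgomery, \emph{Hopf algebras and their actions on rings}, CBMS Regional Conf. Ser. in Math. \textbf{82}, Amer. Math. Soc., 1993.

\bibitem[N]{N} A. Neeman, \emph{Triangulated categories}, Ann. of Math. Stud. \textbf{148}, Princeton Univ. Press, 2001.

\bibitem[R]{R} J. Rickard, \emph{Derived categories and stable equivalence}, J. Pure Appl. Algebra \textbf{61} (1989), 303--317.

\bibitem[X]{X} R. Xiong, \emph{On the Andruskiewitsch--Schneider conjecture}, arXiv:2612.22198.

\end{thebibliography}

\end{document}
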